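\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[An exotic orbit closure]{An exotic orbit closure in the
$\PSL_2(\C)$-character variety of a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed orientable surface of genus $g\ge 2$. We show that there
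are faithful, purely loxodromic representations of $\pi_1(S)$ onto dense
subgroups of $\PSL_2(\C)$ whose $\Out(\pi_1(S))$-orbit closure is nowhere dense
in the character variety, and yet is not contained, even locally, in any
real-analytic hypersurface. This orbit closure lies in the component which
contains no discrete faithful representations. So there is no Ratner-type
classification of orbit closures, even far from the Kleinian groups.

The same representations admit no equivariant branched minimal surface in
hyperbolic $3$-space. The proofs rest on a mountain pass argument for the energy
functional on Teichm\"uller space.
\end{abstract}

\maketitle

\section{Introduction}

If $S$ is a closed oriented surface of genus $g\ge 2$, then the
$\PSL_2(\C)$-character variety $X(S)$ of $\pi_1(S)$ has two components. The first,
$X_0(S)$, consists of the representations which lift to $\SL_2(\C)$, and contains
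the space $AH(S\times I)$ of marked hyperbolic $3$-manifolds homotopy equivalent
to $S$. The second, $X_1(S)$, contains no discrete faithful representation. The
group $\Out(\pi_1(S))$ acts on both. In this paper we study the closures of its
orbits.

The expected picture is that hyperbolic $3$-manifolds account for all of the
orderly behavior of this action. Goldman conjectured that the interior of
$AH(S\times I)$ is the largest domain of discontinuity, and one expects the action
to be ergodic on $X_0(S)-AH(S\times I)$ and on $X_1(S)$ (see Goldman
\cite{goldman-survey}, Canary--Storm \cite{CS} and Canary \cite{canary-survey}).
Tan, Zhang and Zhang \cite{TZZ} recently proved Bowditch's closely related
conjecture for the once-punctured torus. March\'e--Wolff \cite{MW}, Lin \cite{lin}
and Wan \cite{wan} have established many cases of the ergodicity conjecture for
$\PSL_2(\R)$.

For other target groups one can go beyond ergodicity and say which orbits are
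dense. Previte and Xia \cite{PX} proved that a representation into
$\mathrm{SU}(2)$ has dense orbit whenever it has dense image. Ghazouani
\cite{ghazouani} used Ratner's theorem to study the analogous question for the
affine group of $\C$. One might therefore hope that a faithful, purely loxodromic
representation with dense image in $\PSL_2(\C)$ has an orbit which is somewhere
dense, or at least that the exceptions lie in countably many proper real-algebraic
subsets. Complicated orbit closures are known to occur in the boundary of
$AH(S\times I)$ (see Souto--Storm \cite{SS}), but they consist of discrete
representations.

Our main result is that both hopes fail in every genus.

\begin{theorem}\label{main}
There is a non-empty closed $\Out(\pi_1(S))$-invariant subset $Y(S)$ of $X_1(S)$
with the following properties.
\begin{enumerate}
\item $Y(S)$ is nowhere dense in $X_1(S)$.
\item No non-empty open subset of $Y(S)$ is contained in a real-analytic
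subset of positive codimension.
\item Every character in a dense $G_\delta$ subset of $Y(S)$ is faithful, is
purely loxodromic, has dense image in $\PSL_2(\C)$, and has orbit closure equal
to $Y(S)$.
\end{enumerate}
\end{theorem}

By (2) and Baire's theorem, the characters in (3) may be chosen to avoid any
prescribed countable family of real-analytic hypersurfaces. So no genericity
condition of this kind on a character of $X_1(S)$ forces its orbit to be dense.

The set $Y(S)$ is easy to describe. Let $\E(S)\subset X_1(S)$ be the set of
characters of representations into $\PSL_2(\R)$ which have Euler class $2g-3$
and take some simple closed curve $\gamma$ to an elliptic element. Given such a
character $\sigma$ and $t\in\C$, one may twist $\sigma$ along $\gamma$ by a screw
motion of complex length $t$ to obtain a character $\Phi^\gamma_t(\sigma)$. If $t$
is imaginary, this character is again real. Otherwise, the twist moves the
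invariant planes of the two sides of $\gamma$ a distance $|\re t|$ apart. We
define
$$Y(S)=\overline{\{\Phi^\gamma_t(\sigma)\ |\ \sigma\in\E(S),\
\gamma \text{ simple},\ \sigma(\gamma)\text{ elliptic},\ t\in\C\}}.$$

The difficulty is to see that $Y(S)$ is not all of $X_1(S)$. We separate it from
the rest of the component with an invariant of a variational nature. For $X$ in the
Teichm\"uller space $\T(S)$, let $E_\rho(X)$ be the infimum of the energies of
$\rho$-equivariant maps $\tilde X\to\HH^3$, and let
$$A(\rho)=\inf_{X\in\T(S)}E_\rho(X).$$
One may think of $A(\rho)$ as the least area of an equivariant surface. It is an
upper semicontinuous, $\Out(\pi_1(S))$-invariant function.

\begin{theorem}\label{area}
Every $\rho\in X_1(S)$ satisfies $A(\rho)\le 2\pi(2g-3)$. Equality holds at every
point of $Y(S)$.
\end{theorem}

Schoen--Yau \cite{SY} and Sacks--Uhlenbeck \cite{SU} found minimal surfaces by
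minimizing energy over Teichm\"uller space, and Goldman and Wentworth \cite{GW}
showed that $E_\rho$ is proper when $\rho$ is convex cocompact. Theorem \ref{area}
shows that for a faithful representation with dense image, $E_\rho$ need not have
a critical point of any kind.

\begin{corollary}\label{nominimal}
If $\rho\in Y(S)$ does not preserve a totally geodesic plane, then there is no
$\rho$-equivariant branched minimal immersion of $\tilde S$ into $\HH^3$. In
particular, this holds for some faithful, purely loxodromic representations with
dense image.
\end{corollary}

The proof of Theorem \ref{area} also yields the following estimate, which we use
to establish the second part of Theorem \ref{main}. Here $\ell$ denotes
translation length in $\HH^3$ and $i$ denotes geometric intersection number.

\begin{theorem}\label{length}
Suppose that $\sigma\in\E(S)$ takes the simple closed curve $\gamma$ to an elliptic
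element. Then, for every simple closed curve $\delta$ and every $t\in\C$,
$$\ell\big(\Phi^\gamma_t(\sigma)(\delta)\big)\ \ge\ |\re t|\ i(\gamma,\delta).$$
\end{theorem}

In other words, a simple closed curve which crosses $\gamma$ can fail to be
loxodromic only at the real points of the twist orbit. There is a classical
statement of this kind on the one-holed torus, where it expresses the reality of
the spectrum of a periodic Schr\"odinger operator (see Cantat \cite{cantat}). The
form of the estimate is that of Herman's lower bound for Lyapunov exponents
\cite{herman}. The construction of $Y(S)$ may be compared with the work of Chaika,
Smillie and Weiss \cite{CSW}, who found exotic horocycle orbit closures by
displacing an invariant submanifold of a stratum of translation surfaces.

We do not settle the conjectures mentioned above. In particular, we do not know
whether $Y(S)$ has measure zero, as it must if the action on $X_1(S)$ is ergodic.

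\bigskip\noindent
{\bf Outline of paper:} In section 2, we collect facts about twist flows, real
characters and harmonic maps.

In section 3, we study $E_\rho$ when $\rho$ does not lift. An equivariant minimal
surface must then have a branch point, so it has area at most $2\pi(2g-3)$. (For a
fixed Riemann surface this is part of Hitchin's analysis of Higgs bundles of odd
degree \cite{hitchin}, see also Loftin--McIntosh \cite{LM}.) We show that the bound
survives when the surfaces are only nearly minimal and are allowed to degenerate.
It follows that every sublevel set of $E_\rho$ above the level $2\pi(2g-3)$ is
non-empty and connected.

In section 4, we prove Theorems \ref{area} and \ref{length}. If
$\rho=\Phi^\gamma_t(\sigma)$ and $\re t\ne0$, we show that $E_\rho$ exceeds
$2\pi(2g-3)$ by a definite multiple of the length of $\gamma$, as long as this
length is small. So there is a wall in $\T(S)$ which the low sublevel sets cannot
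cross. Since they are connected, they are confined to the region where $\gamma$ is
short. In this way a local estimate controls $E_\rho$ on all of $\T(S)$.

In section 5, we prove Theorem \ref{main}. The main tool is the observation that
if $\gamma$ is loxodromic, but is close to an irrational rotation, then the powers
of the Dehn twist about $\gamma$ approximate the entire complex twist flow.

\section{Preliminaries}

We write $\pi=\pi_1(S)$, $G=\PSL_2(\C)$ and
$$A_g=2\pi(2g-3)=2\pi|\chi(S)|-2\pi,$$
relying on context to distinguish the group $\pi$ from the number. Simple closed
curves are assumed to be homotopically non-trivial, and the identity is not
regarded as elliptic. We often use the same letter for a representation and its
character.

\subsection{The character variety}

Goldman \cite{goldman-components} showed that $\Hom(\pi,G)$ has two components,
one consisting of the representations which lift to $\SL_2(\C)$. A representation
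which fixes a point of $\widehat\C$ may be deformed to the trivial one, so it lifts.
The non-liftable representations are therefore irreducible and have finite
centralizers. They form a connected complex manifold (see
\cite{goldman-symplectic}), and $X_1(S)$ is the space of their conjugacy classes.

We call $\rho\in X_1(S)$ {\em elementary} if it preserves a point or a geodesic in
$\HH^3$. Near a non-elementary character, $X_1(S)$ is a complex manifold of
dimension $6g-6$ with a holomorphic symplectic form. If $w\in\pi$, we let
$T_w(\rho)=\tr^2\rho(w)$ and let $V_w$ be the Hamiltonian vector field of $T_w$.

\begin{lemma}\label{span}
Let $\gamma$ be a simple closed curve and let $\rho\in X_1(S)$ be faithful and
non-elementary. The vectors $V_\delta(\rho)$, where $\delta$ is a simple closed
curve with $i(\gamma,\delta)>0$, span the tangent space at $\rho$ over $\C$.
\end{lemma}

\begin{proof}
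Remove a disk from $S$. A neighborhood of $\rho$ is identified with an open subset
of the variety of $\SL_2(\C)$-characters of the resulting surface which take its
boundary to $-I$. The coordinate ring of this variety is generated by the traces
of finitely many simple closed curves (see Goldman--Xia \cite{GX}). The image of
such a generating family under a mapping class is another one, so we may assume
that each of the curves crosses $\gamma$. The differentials of their traces span
the cotangent space. No trace vanishes at $\rho$, since $\rho$ is faithful, so the
same is true of the squares of the traces.
\end{proof}

\subsection{Twist flows}\label{sec:twist}

Let $\gamma$ be an oriented simple closed curve and suppose that $\rho(\gamma)$ is
elliptic or loxodromic. Orient its axis, and let $z_t\in G$ be the screw motion of
complex length $t\in\C/2\pi i\Z$ along this axis. We define $L(\rho)$ by
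$\rho(\gamma)=z_{L(\rho)}$.

Let $\tilde\gamma\subset\tilde S$ be the lift preserved by $\gamma\in\pi$. Its
translates cut $\tilde S$ into regions. Fix a region $v_0$ and assign an element
$B_v\in G$ to each region by requiring that $B_{v_0}=1$ and that
$$B_{v'}=B_v\,\rho(h)z_t\rho(h)^{-1}$$
whenever $v$ and $v'$ lie immediately to the left and right of $h\tilde\gamma$. Then
$\rho_t(w)=B_{wv_0}\rho(w)$ is a representation, and
$B_{wv}=\rho_t(w)B_v\rho(w)^{-1}$ for all $w$ and $v$. We denote its character by
$\Phi_t^\gamma(\rho)$. Reversing the orientation of the axis replaces $t$ by $-t$.
Wherever $T_\gamma$ stays close to a number other than $0$ and $4$, we choose the
orientation so that $L$ is holomorphic. Then $\Phi^\gamma_t$ is a holomorphic flow
which preserves $L$, and $V_\gamma$ is a scalar multiple of its generator (see
Goldman \cite{goldman-flows,goldman-complex}). If $\tau_\gamma$ is the Dehn twist
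about $\gamma$ in the appropriate direction, then
\begin{equation}\label{dehn}
\tau_\gamma^k(\rho)=\Phi^\gamma_{kL(\rho)}(\rho).
\end{equation}

\begin{lemma}\label{degree}
Suppose that $\rho$ is faithful, that $\rho(\gamma)$ is not parabolic and that
$n=i(\gamma,w)>0$. Then $T_w(\Phi^\gamma_t(\rho))$ is a Laurent polynomial in $e^t$
whose highest and lowest terms have degrees $n$ and $-n$.
\end{lemma}

\begin{proof}
Let $h_1\tilde\gamma,\ldots,h_n\tilde\gamma,h_{n+1}\tilde\gamma$ be consecutive
lifts crossed by the axis of $w$, with $h_{n+1}=wh_1$. The elements
$g_j=h_j^{-1}h_{j+1}$ do not lie in $\langle\gamma\rangle$, and $\rho_t(w)$ is
conjugate to $\prod_j z_{\pm t}\,\rho(g_j)$. In a basis which diagonalizes $z_t$,
the coefficients of $e^{nt/2}$ and $e^{-nt/2}$ in the trace are products of
matrix entries of the $\rho(g_j)$. If one of these entries vanished, then
$\rho(\gamma)$ and $\rho(g_j\gamma g_j^{-1})$ would share a fixed point in
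$\widehat\C$ and generate a solvable group. But $\gamma$ and $g_j\gamma g_j^{-1}$
generate a free group of rank two.
\end{proof}

\begin{lemma}\label{approx}
Suppose that $\{\rho_n\}$ converges to a non-elementary character $\sigma$, that
$\sigma(\gamma)$ is elliptic of infinite order and that each $\rho_n(\gamma)$ is
loxodromic. Then, for every $\eta>0$, the lattice $\Z L(\rho_n)+2\pi i\Z$ is
$\eta$-dense in $\C$ for all large $n$. In particular, for every $t\in\C$ there are
integers $k_n$ such that $k_nL(\rho_n)\to t$ modulo $2\pi i$ and
$\tau_\gamma^{k_n}(\rho_n)\to\Phi_t^\gamma(\sigma)$.
\end{lemma}

\begin{proof}
Choose $N$ so that $\{jL(\sigma)\ |\ 0\le j\le N\}$ is $\eta/3$-dense in
$i\R/2\pi i\Z$. The real part of $L(\rho_n)$ is non-zero and tends to $0$. So, if
$n$ is large, then for any $t$ there is $k$ with $|\re(t-kL(\rho_n))|<\eta/3$, and
then $j\le N$ so that $(k+j)L(\rho_n)$ is within $\eta$ of $t$ modulo $2\pi i$. The
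last statement follows from (\ref{dehn}).
\end{proof}

\subsection{Real characters}\label{sec:real}

Let $P\subset\HH^3$ be the oriented plane preserved by $\PSL_2(\R)$. If
$\sigma:\pi\to\PSL_2(\R)$ has Euler class $2g-3$, then the pull-back of the area
form by any piecewise smooth $\sigma$-equivariant map $\tilde S\to P$ has integral
$A_g$ over $S$. Since the Euler class is odd, $\sigma$ does not lift. An element of
$G$ which turns $P$ over conjugates representations of Euler class $3-2g$ to
representations of Euler class $2g-3$, so $\E(S)$ and $Y(S)$ are invariant under all
of $\Out(\pi)$. Notice that $\E(S)$ is open in the space of real characters.

We will use two results about $\PSL_2(\R)$.

\medskip\noindent
{\bf Theorem (DeBlois--Kent \cite{DK}).} {\em Faithful representations are dense in
$\Hom(\pi,\PSL_2(\R))$.}

\medskip\noindent
{\bf Theorem (March\'e--Wolff \cite{MW}).} {\em If $|k|\le 2g-3$ and
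$(g,k)\ne(2,0)$, then the mapping class group acts ergodically on the set of
$\PSL_2(\R)$-characters of Euler class $k$ which take some simple closed curve to a
non-hyperbolic element.}

\medskip

The first implies that $Y(S)$ is unchanged if we use only faithful $\sigma$ in its
definition. The second implies that every non-empty open subset of $\E(S)$ has a
translate which meets any other.

Here is an example of a point of $\E(S)$. Fix $\theta\in(0,\pi)$. Choose hyperbolic
surfaces of genus $1$ and $g-1$, each with one cone point, of angles $\theta$ and
$2\pi-\theta$ (see Troyanov \cite{troyanov}). A shortest non-separating loop
$\beta$ on the first is a simple closed geodesic which misses the cone point. Slit
the two surfaces along short geodesic segments of equal length issuing from the
cone points, and glue them crosswise along the slits. The two cone points merge to
a smooth point, and the other endpoints form a point of angle $4\pi$. We obtain a
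hyperbolic structure on $S$ with one simple branch point and area $A_g$, in which
$\beta$ is a closed geodesic missing the branch point. Its holonomy has Euler class
$2g-3$ and takes the curve formed by the slits to a rotation of angle $\theta$.

Every non-trivial $w\in\pi$ crosses some image of this curve under the mapping class
group. So Lemma \ref{degree} shows that $T_w$ is not constant on $X_1(S)$, and hence
is not constant on any non-empty open subset of it.

\subsection{Harmonic maps}

Let $X\in\T(S)$ and let $f:\tilde X\to\HH^3$ be $\rho$-equivariant. If
$\lambda_1\ge\lambda_2$ are the singular values of $df$ in a conformal coordinate,
then the energy density $e$, the Jacobian $J$ and the Hopf differential
$\varphi=\langle f_z,f_z\rangle\,dz^2$ satisfy
$$2e=\lambda_1^2+\lambda_2^2,\qquad J=\lambda_1\lambda_2,\qquad
4|\varphi|=\lambda_1^2-\lambda_2^2.$$
We denote the integrals of $e$, $J$ and $|\varphi|$ over $X$ by $E(f)$, $\Area(f)$
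and $\|\varphi\|$. Since $4|\varphi|^2=e^2-J^2\le 2e(e-J)$, we have
\begin{equation}\label{hopf}
2\|\varphi\|^2\le E(f)\,\big(E(f)-\Area(f)\big).
\end{equation}

A smooth equivariant map may be deformed along with the representation, so $A$ is
upper semicontinuous on $X_1(S)$. By using the conformal structure of the induced
metric, plus a small multiple of a fixed metric, one sees that $A(\rho)\le\Area(f)$
for every smooth equivariant $f$. In particular, $A(\rho)=0$ if $\rho$ is elementary.

If $\rho\in X_1(S)$ is non-elementary, then for each $X$ there is a unique
equivariant harmonic map. It is smooth and is the unique minimizer of energy among
locally Lipschitz equivariant maps (see Donaldson \cite{donaldson} and Corlette
\cite{corlette}). Its Hopf differential $\varphi_X$ is holomorphic. The function
$E_\rho$ is smooth, and its differential at $X$ is a fixed non-zero multiple of
$\re\varphi_X$ (see \cite{DW,slegers}). So the norm of $dE_\rho$ in the
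Teichm\"uller metric is a fixed multiple of $\|\varphi_X\|$. An equivariant
{\em branched minimal immersion} is a non-constant equivariant harmonic map whose
Hopf differential vanishes.

We write $\ell_X(\gamma)$ for the hyperbolic length of $\gamma$ on $X$. By Wolpert's
lemma \cite{wolpert}, $\log\ell_X(\gamma)$ is a Lipschitz function of $X$ in the
Teichm\"uller metric.

\begin{lemma}\label{pinch}
If $\delta$ is a simple closed curve and $\rho(\delta)$ is elliptic, then there is a
sequence $\{X_n\}$ in $\T(S)$ such that $E_\rho(X_n)$ is bounded and
$\ell_{X_n}(\delta)\to0$.
\end{lemma}

\begin{proof}
Choose a smooth equivariant map which takes each lift of an annular neighborhood of
$\delta$ to a point fixed by its stabilizer. Lengthening the annulus does not change
the energy.
\end{proof}

\section{The energy of a non-liftable representation}

In this section we fix a non-elementary $\rho\in X_1(S)$ and show that $E_\rho$ has
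no critical points above the level $A_g$, not even at infinity. We begin by bounding
the energy which can be lost in a neck.

\begin{lemma}\label{neck}
If $f$ is an equivariant harmonic map and $C\subset X$ is a compact annulus with
smooth boundary, then
$$\int_Ce\ \le\ 2\int_C|\varphi|+\int_{\partial C}|df|.$$
\end{lemma}

\begin{proof}
Let $b$ be a Busemann function based at a point of $\widehat\C$ fixed by the
holonomy of $C$. Then $d(b\circ f)$ descends to $C$. The Hessian of $b$ is the
hyperbolic metric minus $db^2$, and $f$ is harmonic, so
$$\Delta(b\circ f)=|df|^2-|d(b\circ f)|^2\ \ge\ \lambda_2^2=e-2|\varphi|.$$
Now integrate over $C$.
\end{proof}

Call a sequence $\{X_n\}$ in $\T(S)$ {\em almost critical} if $E_\rho(X_n)$ is
bounded and $\|\varphi_{X_n}\|\to0$. Let $f_n$ be the associated harmonic maps.

After passing to a subsequence, the unmarked surfaces $X_n$ converge in the
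Deligne--Mumford compactification. Thus a multicurve on $X_n$, possibly empty, is
pinched, and its complement converges to a union of finite area hyperbolic surfaces
$Z_1,\ldots,Z_k$, which we call the {\em pieces}. Each pinched curve corresponds to a
pair of punctures, which we call a {\em node}. A {\em core} of $Z_j$ is the complement
of horoball neighborhoods of its punctures. We identify it with a subsurface of
$X_n$ for large $n$.

Harmonic maps of bounded energy into $\HH^3$ satisfy interior bounds on all their
derivatives (see \cite{SY}). So, after composing with isometries and passing to a
further subsequence, the maps $f_n$ converge smoothly on compact sets to an
equivariant harmonic map $u_j:\tilde Z_j\to\HH^3$ of finite energy. The Hopf
differential of $u_j$ vanishes, so $u_j$ is either constant or a branched minimal
immersion, and its energy is its area. We define the {\em deficit} of $Z_j$ to be
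$$D_j=2\pi|\chi(Z_j)|-\Area(u_j).$$
If $u_j$ is constant, then $D_j\ge2\pi$.

\begin{lemma}\label{identity}
For every $\eta>0$ there are cores such that, for all large $n$, the energy of $f_n$
outside of their union is less than $\eta$. Consequently
$$\lim E_\rho(X_n)=A_g+2\pi-\sum_jD_j.$$
\end{lemma}

\begin{proof}
Since $u_j$ has finite energy, there are horocycles, arbitrarily far out in each
cusp, along which $\int|du_j|$ is as small as we like. Use them to bound the cores,
and apply Lemma \ref{neck} to the complementary annuli in $X_n$.
\end{proof}

We next relate the deficit to the holonomy around the punctures. Identify $G$ with
the bundle of oriented orthonormal frames of $\HH^3$. Suppose that $K$ is an oriented
surface and that $u:\tilde K\to\HH^3$ is an equivariant immersion. A unit tangent
vector of $\tilde K$ determines a frame, whose first vector points along its image
and whose third vector is the positive normal. We obtain an equivariant map
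$F:T^1\tilde K\to G$. A loop in $T^1K$ lifts to a path in $T^1\tilde K$, whose image
under $F$ lifts to a path $\tilde F:[0,1]\to\SL_2(\C)$. Assigning
$\tilde F(1)\tilde F(0)^{-1}$ to the loop defines a homomorphism
$$\pi_1(T^1K)\to\SL_2(\C)$$
which lifts the holonomy and takes the fiber to $-I$. The {\em signed trace} of an
embedded closed curve in $K$ is the trace of the image of its loop of unit tangents.
It is invariant under isotopy and depends continuously on $u$.

\begin{lemma}\label{angles}
Suppose that $u_j$ is not constant. Then it has a finite number $b_j$ of branch
points, counted with multiplicity, and there is a number $\alpha_p\ge0$ for each
puncture $p$ of $Z_j$ such that
$$D_j=\tfrac12\int|\II|^2\,dA+2\pi b_j+\sum_p\alpha_p,$$
where $\II$ is the second fundamental form. Moreover, a small loop about $p$ has
signed trace $2\cos(\alpha_p/2)$.
\end{lemma}

\begin{proof}
Use conformal coordinates $(s,\theta)\in[0,\infty)\times\R/2\pi\Z$ near $p$ and write
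the induced metric as $e^{2v}(ds^2+d\theta^2)$. Its curvature is $-1-\frac12|\II|^2$
away from the branch points, so $v$ is subharmonic and its mean $\bar v(s)$ over
circles is convex. The area is finite, so $\bar v$ is decreasing. Let
$$\alpha_p=-2\pi\lim_{s\to\infty}\bar v'(s)\ \ge\ 0.$$
The circle at height $s$ has total geodesic curvature $2\pi\bar v'(s)$, when viewed
as part of the boundary of a core. Applying the Gauss--Bonnet theorem to larger and
larger cores gives the formula for $D_j$, and shows that all its terms are finite.

Since $\int(1+|\II|^2)\,dA<\infty$, there are heights $s_m\to\infty$ at which
$\int e^v(1+|\II|)\,d\theta\to0$. Along the circle at height $s_m$, the frame $F$
satisfies
$$F^{-1}\partial_\theta F=\pm(\partial_sv)R+O\big(e^v(1+|\II|)\big),$$
where $R$ generates the rotations about the normal and the sign is fixed. The
one-parameter group generated by $R$ is compact. So
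$\tilde F(0)^{-1}\tilde F(2\pi)$ converges to $\exp(\mp\alpha_pR)\in\SL_2(\C)$, which has
trace $2\cos(\alpha_p/2)$. The signed trace is independent of $m$ for large $m$, so
it equals this limit.
\end{proof}

The following lemma is the only place where we use that $\rho$ does not lift.

\begin{lemma}\label{parity}
Either some $u_j$ is constant, or some $u_j$ has a branch point, or
$\alpha_p+\alpha_q\ge2\pi$ for some node $\{p,q\}$. In particular,
$\sum_jD_j\ge2\pi$.
\end{lemma}

\begin{proof}
Suppose not, and fix a core $K_j$ of each piece. For large $n$, the map $f_n$ is an
immersion over each $K_j$. It defines a homomorphism
$\hat\rho_j:\pi_1(T^1K_j)\to\SL_2(\C)$ which lifts $\rho$ and takes the fiber to $-I$.

Let $c$ be the pinched curve associated to a node $\{p,q\}$. The two sides of $c$
provide two lifts of $\rho(c)$, which are either equal or opposite. Their traces
converge to $2\cos(\alpha_p/2)$ and $2\cos(\alpha_q/2)$. Since $\alpha_p,\alpha_q\ge0$
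and $\alpha_p+\alpha_q<2\pi$, the sum of these numbers is positive. So the two lifts
are equal for large $n$.

The group $\pi_1(T^1S)$ is the fundamental group of a graph of groups with vertex
groups $\pi_1(T^1K_j)$. Each edge group is generated by the fiber and the loop of
tangents to a pinched curve. We have shown that the $\hat\rho_j$ agree on the edge
groups. Choosing arbitrary lifts of the images of the stable letters, we extend them
to a lift $\hat\rho:\pi_1(T^1S)\to\SL_2(\C)$ of $\rho$ which takes the fiber to $-I$.
Since $\chi(S)$ is even, there is a homomorphism $\pi_1(T^1S)\to\{\pm I\}$ which also
takes the fiber to $-I$. Its product with $\hat\rho$ descends to a lift of $\rho$ on
$\pi_1(S)$, which is a contradiction.
\end{proof}

We can now prove the main result of the section.

\begin{prop}\label{connected}
Let $\rho\in X_1(S)$ be non-elementary and let $a>A_g$. Then
$$\T_a=\{X\in\T(S)\ |\ E_\rho(X)<a\}$$
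is non-empty and path connected. Moreover, every subset of $\T(S)$ on which $E_\rho$
is bounded lies within bounded Teichm\"uller distance of $\T_a$.
\end{prop}

\begin{proof}
Fix $a'\in(A_g,a)$ and $b\ge a$. By Lemmas \ref{identity} and \ref{parity}, there is
no almost critical sequence with $E_\rho\ge a'$. So there is $c>0$ such that
$\|dE_\rho\|\ge c$ wherever $a'\le E_\rho\le b$.

Use a partition of unity to construct a smooth vector field $\xi$ on $\T(S)$, of
Teichm\"uller norm at most $1$, such that $dE_\rho(\xi)\le0$ everywhere and
$dE_\rho(\xi)\le-c/2$ wherever $a'\le E_\rho\le b$. The Teichm\"uller metric is
complete, so $\xi$ has a flow. The time $2(b-a')/c$ map of the flow takes
$\{E_\rho\le b\}$ into $\T_a$ and moves points a bounded distance. As $b$ is
arbitrary, this shows that $\T_a$ is non-empty and proves the last statement.

Given two points of $\T_a$, join them by a path in $\T(S)$ and choose $b$ larger than
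the maximum of $E_\rho$ on the path. The flow pushes the path into $\T_a$, and keeps
its endpoints in $\T_a$ while doing so.
\end{proof}

\section{Twisting along an elliptic curve}

Throughout this section, $\sigma\in\E(S)$ is faithful, $\gamma$ is a simple closed
curve with $\sigma(\gamma)$ elliptic, and
$$\rho=\Phi^\gamma_t(\sigma),\qquad h=|\re t|>0.$$
The image of $\rho$ contains a conjugate of a non-abelian free subgroup of
$\PSL_2(\R)$, so $\rho$ is non-elementary. Constants may depend on $\rho$ and $\gamma$.

With the notation of section \ref{sec:twist}, let $P_v=B_v(P)$. Let $d_v$ be the signed
distance to $P_v$, and let $\omega_v$ be the pull-back of the area form of $P_v$ by the
nearest point projection $r_v:\HH^3\to P_v$. These objects are permuted equivariantly
by $\rho$. If $v$ and $v'$ are adjacent, then the lift of $\gamma$ between them is
associated to a rotation whose axis is perpendicular to both $P_v$ and $P_{v'}$. On
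this axis, $|d_v-d_{v'}|=h$.

Let $f$ be a smooth $\rho$-equivariant map and let $c\subset S$ be a smooth embedded
curve isotopic to $\gamma$. The regions cut out by the lifts of $c$ correspond to the
regions $v$. The functions $d_v\circ f$ and the forms $f^*\omega_v$, each considered
on its own region, descend to a function $d$ and a form $\omega$ on $S-c$. Let
$$I(f,c)=\int_{S-c}\omega$$
and let $|f(c)|$ be the length of the image of one period of a lift of $c$.

\begin{lemma}\label{calibration}
There is a constant $C$ such that, for all $X$, $f$ and $c$,
\begin{enumerate}
\item $|I(f,c)-A_g|\le C\,|f(c)|^2$,
\item $I(f,c)\le\Area(f)\le E(f)$, and
\item $\displaystyle E(f)-I(f,c)\ \ge\
\int_{X-c}\max\big\{\tfrac12|\nabla d|^2,\ e\tanh^2d\big\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
First suppose that $f$ takes each lift of $c$ into the axis of the associated
rotation. Then the maps $B_v^{-1}\circ r_v\circ f$ agree along the lifts of $c$ and
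define a $\sigma$-equivariant map $\tilde S\to P$. So $I(f,c)=A_g$.

In general, the rotation moves each point of the image of the lift a distance at most
$|f(c)|$. Its angle is fixed and non-zero, so this image lies within $C'|f(c)|$ of the
axis, for some constant $C'$. Joining each of its points to the nearest point of the
axis, we get a ruled annulus of area at most $C'|f(c)|^2$. Inserting two copies of this
annulus along $c$ reduces us to the previous case. Since $r_v$ does not increase area,
we obtain (1), and also (2).

The metric of $\HH^3$ is $(dd_v)^2+\cosh^2(d_v)\,g_{P_v}$. So the density of $\omega$ is
at most
$$e(r_v\circ f)=\frac{e-\frac12|\nabla d|^2}{\cosh^2d},$$
which implies (3).
\end{proof}

The next proposition provides the wall described in the introduction. A surface
whose energy is close to $A_g$ must stay close to the planes $P_v$, so it must travel
a distance $h$ inside the collar of $\gamma$.

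\begin{prop}\label{wall}
There are $\epsilon,\kappa>0$ such that if $\ell_X(\gamma)\le\epsilon$, then
$$E_\rho(X)\ge A_g+\kappa\,\ell_X(\gamma).$$
\end{prop}

\begin{proof}
If not, there is a sequence $\{X_n\}$ with $\ell_n=\ell_{X_n}(\gamma)\to0$ whose
harmonic maps satisfy $E(f_n)\le A_g+o(\ell_n)$. The standard collar of $\gamma$ in
$X_n$ is conformally $[-m_n,m_n]\times\R/2\pi\Z$, where $m_n$ is comparable to
$1/\ell_n$. Let $\eta_n$ be the energy of $f_n$ on the middle half of the collar. By
the Cauchy--Schwarz inequality, one of the circles $c_n$ in the middle half satisfies
$|f_n(c_n)|^2\le4\pi\eta_n/m_n$. Parts (1) and (2) of Lemma \ref{calibration} give
\begin{equation}\label{squeeze}
A_g-O(\eta_n/m_n)\le I(f_n,c_n)\le\Area(f_n)\le E(f_n)\le A_g+o(1/m_n).
\end{equation}
Since $\eta_n$ is bounded, $E(f_n)\to A_g$ and, by (\ref{hopf}), $\{X_n\}$ is almost
critical. Pass to a subsequence as in section 3. The curve $\gamma$ is pinched to a
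node, and Lemma \ref{identity} shows that
$$\sum_jD_j=2\pi\qquad\text{and}\qquad\eta_n\to0.$$
Returning to (\ref{squeeze}), we see that $E(f_n)-I(f_n,c_n)=o(1/m_n)$. Let $d_n$ be
the function on $X_n-c_n$ associated to $f_n$ and $c_n$. Part (3) of Lemma
\ref{calibration} now gives
\begin{equation}\label{small}
\int_{X_n-c_n}|\nabla d_n|^2=o(1/m_n)\qquad\text{and}\qquad
\int_{X_n-c_n}e(f_n)\tanh^2d_n\to0.
\end{equation}

By the first estimate and the Cauchy--Schwarz inequality, the mean of $d_n$ over
circles varies by $o(1)$ on each of the two parts into which $c_n$ divides the collar.
Since $|f_n(c_n)|\to0$, the image of $c_n$ approaches the axis, so $d_n$ jumps by
$\pm h+o(1)$ across $c_n$, with a constant sign. Therefore, the means of $d_n$ over the two
boundary circles of the collar differ by $h+o(1)$.

Let $Z$ and $Z'$ be the pieces on the two sides of $\gamma$. The boundary circles of
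the collar lie in fixed cores of $Z$ and $Z'$. On any core, the functions $d_n$ are
uniformly Lipschitz and their gradients tend to $0$ in $L^2$, so their oscillation
tends to $0$. It follows that $Z\ne Z'$. It also follows that, after passing to a
subsequence and possibly exchanging $Z$ and $Z'$, we have $|d_n|\ge h/3$ on every core
of $Z$ for all large $n$. The second estimate in (\ref{small}) then implies that the
limiting map on $Z$ is constant. So $Z$ has deficit at least $2\pi$.

The piece $Z'$ has positive deficit as well. This is clear if its limiting map is
constant. Otherwise, let $p$ be its puncture associated to $\gamma$. Lemma
\ref{angles} gives $4\cos^2(\alpha_p/2)=\tr^2\sigma(\gamma)<4$, so $\alpha_p>0$. All
deficits are non-negative, so $\sum_jD_j>2\pi$, which is a contradiction.
\end{proof}

Combining the wall with the connectedness of sublevel sets gives global control.

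\begin{prop}\label{global}
For every $X\in\T(S)$ we have $E_\rho(X)>A_g$. Moreover, if $\delta$ is a simple
closed curve with $i(\gamma,\delta)>0$, then $\rho(\delta)$ is not elliptic.
\end{prop}

\begin{proof}
Let $a=A_g+\kappa\epsilon$. By Proposition \ref{wall}, $\T_a$ contains no point where
$\ell_X(\gamma)=\epsilon$. Lemma \ref{pinch} provides a sequence of bounded energy
along which the length of $\gamma$ tends to $0$. By Proposition \ref{connected}, this
sequence stays within bounded distance of $\T_a$, so $\T_a$ contains a point where
$\ell_X(\gamma)<\epsilon$. Since $\T_a$ is connected, $\ell_X(\gamma)<\epsilon$ on all
of $\T_a$. Hence $E_\rho>A_g$ on $\T_a$, by Proposition \ref{wall}, while
$E_\rho\ge a$ elsewhere.

Applying Proposition \ref{connected} again, we see that $\ell_X(\gamma)$ is bounded
above on every set where $E_\rho$ is bounded. If $\rho(\delta)$ were elliptic, then
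Lemma \ref{pinch} would give a sequence of bounded energy along which $\delta$ is
pinched. The length of $\gamma$ would tend to infinity along it, by the Collar Lemma.
\end{proof}

We now drop the standing assumptions of the section and prove the results stated in
the introduction.

\medskip\noindent
{\bf Theorem \ref{area}.} {\em Every $\rho\in X_1(S)$ satisfies
$A(\rho)\le2\pi(2g-3)$. Equality holds at every point of $Y(S)$.}

\begin{proof}
The inequality follows from Proposition \ref{connected} if $\rho$ is non-elementary,
and $A(\rho)=0$ otherwise. The characters covered by Proposition \ref{global} are dense
in $Y(S)$ and satisfy $A\ge A_g$. This is a closed condition, since $A$ is upper
semicontinuous.
\end{proof}

In particular, every point of $Y(S)$ is non-elementary, so is a smooth point of
$X_1(S)$.

\begin{proof}[Proof of Corollary \ref{nominimal}]
Let $u$ be a $\rho$-equivariant branched minimal immersion, where $\rho\in Y(S)$. Its
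conformal structure, repeated infinitely often, is an almost critical sequence with one
piece and no nodes. By Lemma \ref{parity}, $u$ has a branch point, so Lemma
\ref{angles} gives
$$A_g=A(\rho)\le E(u)=\Area(u)\le A_g-\tfrac12\int|\II|^2\,dA.$$
Thus $u$ is totally geodesic, and $\rho$ preserves the plane which contains its image.
The last sentence of the corollary follows from part (3) of Theorem \ref{main}, which
is proved in the next section.
\end{proof}

\noindent
{\bf Theorem \ref{length}.} {\em Suppose that $\sigma\in\E(S)$ takes the simple closed
curve $\gamma$ to an elliptic element. Then, for every simple closed curve $\delta$ and
every $t\in\C$,
$$\ell\big(\Phi^\gamma_t(\sigma)(\delta)\big)\ \ge\ |\re t|\ i(\gamma,\delta).$$}

\begin{proof}
By continuity, we may assume that $\sigma$ is faithful. We may also assume that
$n=i(\gamma,\delta)>0$. The function $T_\delta(\Phi_t^\gamma(\sigma))$ is holomorphic
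in $t$ and, by Lemma \ref{degree}, non-constant. By Proposition \ref{global}, it omits
$[0,4)$ when $\re t\ne0$. Being an open map, it omits $[0,4]$ there. So
$$\psi(t)=\ell\big(\Phi^\gamma_t(\sigma)(\delta)\big)-n\re t$$
is harmonic on the half-plane $\re t>0$. It is continuous on the closed half-plane, is
non-negative on the imaginary axis, and is bounded, by Lemma \ref{degree}. Therefore
$\psi\ge0$. The other half-plane is treated in the same way.
\end{proof}

\section{The dynamics on $Y(S)$}

In this section we establish the three parts of Theorem \ref{main} in turn.

\subsection{The set $Y(S)$ is nowhere dense}

Let
$$N=\{\rho\in X_1(S)\ |\ A(\rho)<A_g\}.$$
This set is open and invariant and, by Theorem \ref{area}, is disjoint from $Y(S)$. So
the following proposition implies that $Y(S)$ lies in the frontier of an open set, which
proves part (1).

\begin{prop}\label{frontier}
The closure $\overline N$ contains $Y(S)$.
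\end{prop}

\begin{proof}
Consider the branched hyperbolic structure of section \ref{sec:real}. Triangulate it by
small geodesic triangles, with the branch point as a vertex. By moving the vertices of
the developed triangulation equivariantly, we see that every real character $\sigma$
near its holonomy is the holonomy of a branched hyperbolic structure of area $A_g$ in
which $\beta$ is a simple closed geodesic missing the branch point.

Bend the developing map of this structure along $\beta$ by a small angle $y\ne0$. The
result is equivariant for $\Phi^\beta_{iy}(\sigma)$. It is a local isometry away from
$\beta$ and the branch point, so it has energy $A_g$ in the underlying conformal
structure. It is not smooth, so it does not minimize energy. Hence
$\Phi^\beta_{iy}(\sigma)\in N$, and $\sigma\in\overline N$.

We have shown that the closed invariant set $\overline N$ contains a non-empty open
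subset of $\E(S)$. By the theorem of March\'e and Wolff, it contains $\E(S)$.

Now let $\sigma\in\E(S)$ be faithful, with $\sigma(\gamma)$ elliptic. Since $N$ is open
and $T_\gamma$ is nowhere locally constant, $\sigma$ is a limit of characters in $N$ for
which $\gamma$ is loxodromic. Lemma \ref{approx} implies that
$\Phi^\gamma_t(\sigma)\in\overline N$ for all $t$. These characters are dense in $Y(S)$.
\end{proof}

\subsection{The set $Y(S)$ is not analytic}

\begin{prop}\label{analytic}
Let $W$ be a connected open set of non-elementary characters which meets $Y(S)$. A
real-analytic function on $W$ which vanishes on $W\cap Y(S)$ vanishes identically.
\end{prop}

\begin{proof}
Suppose that some non-zero real-analytic function vanishes on $W\cap Y(S)$. Choose a
point of $W\cap Y(S)$ where its order of vanishing $k$ is least. In local coordinates,
some partial derivative $F$ of order $k-1$ has non-zero differential at this point, and
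$F$ vanishes on $Y(S)$. So, after shrinking $W$, we may assume that $W\cap Y(S)$ is
non-empty and is contained in the smooth hypersurface $H=\{F=0\}$.

Choose $p=\Phi^\gamma_s(\sigma)\in W$, where $\sigma\in\E(S)$ is faithful and
$\sigma(\gamma)$ is elliptic. Then $\sigma(\gamma)$ has infinite order. We abbreviate
$\Phi^\gamma_t$ to $\Phi_t$. We will show that the proper complex subspace
$$K=T_pH\cap iT_pH$$
contains $d\Phi_s(V_\delta(\sigma))$ for every simple closed curve $\delta$ which crosses
$\gamma$. This contradicts Lemma \ref{span}.

\medskip

We first claim that if $q\in Y(S)$ is sufficiently close to $p$ and $q(\gamma)$ is
loxodromic, then $\Phi_t(q)\in H$ for all small $t\in\C$. Choose a closed disk $Q$ about
$0$ in $\C$ and a closed coordinate ball $B$ about $p$ so that $\Phi_t(q)\in W$ for
$t\in Q$ and $q\in B$. The fibers of a projection of a compact semianalytic set have a
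bounded number of components (see Bierstone--Milman \cite{BM}). So there is $M$ such
that, for every $q\in B$ and every chord of $Q$, the function $t\mapsto F(\Phi_t(q))$
either has at most $M$ zeros on the chord or vanishes on it identically.

Since $Y(S)$ is invariant under $\tau_\gamma$, this function vanishes at every point of
the lattice $\Z L(q)+2\pi i\Z$ which lies in $Q$. By Lemma \ref{approx}, the lattice has
a basis $e_1,e_2$ of arbitrarily short vectors if $q$ is close enough to $p$. So the
function vanishes on the chords lying on the lines $je_2+\R e_1$, for $0\le j\le M$. It
therefore vanishes on every chord which is perpendicular to these and passes close to
$0$. This proves the claim.

\medskip

Now fix $\delta$ with $i(\gamma,\delta)>0$. By Lemma \ref{degree}, there are values of $t$
for which $T_\delta(\Phi_t(\sigma))\in(0,4)$. By Theorem \ref{length}, they are all
imaginary. So there is an open interval of real numbers $y$ for which the real character
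$\sigma'=\Phi_{iy}(\sigma)$ satisfies $T_\delta(\sigma')\in(0,4)$. Fix such a $y$.

The twist orbit of $\sigma'$ along $\delta$ lies in $Y(S)$. Let
$q_n=\Phi^\delta_{1/n}(\sigma')$. Theorem \ref{length}, with the roles of the two curves
exchanged, shows that $q_n(\gamma)$ is loxodromic. By Lemma \ref{approx}, there are
integers $k_n$ such that $t_n=k_nL(q_n)$ converges to $s-iy$ modulo $2\pi i$, and
$$p_n=\tau_\gamma^{k_n}(q_n)=\Phi_{t_n}(q_n)\to p.$$
The holomorphic curve $z\mapsto\tau_\gamma^{k_n}(\Phi^\delta_z(q_n))$ lies in $Y(S)$, so
its tangent line at $p_n$ lies in $T_{p_n}H$ for large $n$. By (\ref{dehn}), this complex
line contains a vector of the form
$$d\Phi_{t_n}(V_\delta(q_n))+\zeta_nV_\gamma(p_n),\qquad\zeta_n\in\C.$$
By the claim, $\C V_\gamma(p_n)\subset T_{p_n}H$. So
$\C\,d\Phi_{t_n}(V_\delta(q_n))\subset T_{p_n}H$, and in the limit
$$d\Phi_{s-iy}\big(V_\delta(\Phi_{iy}(\sigma))\big)\in K.$$

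The map $t\mapsto d\Phi_{s-t}(V_\delta(\Phi_t(\sigma)))$ from $\C$ to $T_pX_1(S)$ is
holomorphic, and we have shown that it takes a segment of the imaginary axis into $K$.
So it takes all of $\C$ into $K$. Setting $t=0$ completes the proof.
\end{proof}

This proves part (2) of Theorem \ref{main}.

\subsection{Dense orbits}

It remains to prove part (3). If $w\in\pi$ is non-trivial, then $T_w$ is holomorphic and
nowhere locally constant, so $\im T_w$ does not vanish on any non-empty open subset of
$X_1(S)$. By Proposition \ref{analytic}, its zero set is nowhere dense in $Y(S)$. So
$$Y'=\{\rho\in Y(S)\ |\ T_w(\rho)\notin\R\ \text{ for all }w\ne1\}$$
is a dense $G_\delta$ subset of $Y(S)$.

Every $\rho\in Y'$ is faithful and purely loxodromic. It is not discrete, since discrete
faithful representations lift (see Culler \cite{culler}). So the closure of its image is
a Lie subgroup of $G$ of positive dimension. A proper subgroup of this kind is virtually
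solvable, or is compact, or preserves a plane. The first possibility is ruled out
because $\rho$ is faithful, and the others because the $T_w(\rho)$ are not real. So
$\rho$ has dense image.

\begin{lemma}\label{transitive}
If $W_1$ and $W_2$ are open sets which meet $Y(S)$, then some orbit in $Y(S)$ meets both
of them.
\end{lemma}

\begin{proof}
For $j=1,2$, there is a simple closed curve $\gamma_j$ and a non-empty open subset $U_j$
of $\E(S)$ such that, for each character in $U_j$, the curve $\gamma_j$ is elliptic and
the twist orbit along $\gamma_j$ meets $W_j$. By the theorems of March\'e--Wolff and
DeBlois--Kent, there is a faithful $\sigma\in U_1$ and a mapping class $\psi$ with
$\psi(\sigma)\in U_2$. Since $\sigma\in Y(S)$, it is the limit of a sequence $\{\rho_n\}$
in $Y'$. Apply Lemma \ref{approx} to $\{\rho_n\}$ and $\gamma_1$, and then to
$\{\psi(\rho_n)\}$ and $\gamma_2$. We see that the orbit of $\rho_n$ meets both $W_1$ and
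$W_2$ for all large $n$.
\end{proof}

By Lemma \ref{transitive}, the union of the translates of any non-empty open subset of
$Y(S)$ is dense in $Y(S)$. Intersect these unions over a countable basis for the topology
of $Y(S)$, and intersect the result with $Y'$. By Baire's theorem, we obtain a dense
$G_\delta$ subset of $Y(S)$. Each of its points is faithful and purely loxodromic, has
dense image, and has orbit closure $Y(S)$. This completes the proof of Theorem
\ref{main}.

\end{document}
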